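\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm}

\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\G{{\mathcal G}}
\def\eps{\varepsilon}
\def\KL{\mathrm{KL}}
\def\Var{\mathrm{Var}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Hyperuniformity and the roughness exponent\\ of the anchored Toom interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The anchored Toom interface is a spin system on $\N$ in which a spin is exchanged with the first opposite spin to its right. In 1991 Derrida, Lebowitz, Speer and Spohn predicted that, at equilibrium, the sum of the first $n$ spins fluctuates much less than $\sqrt n$, and that it fluctuates on the scale $n^{1/4}$ when the two signs move at the same rate. We prove both statements. For equal rates the variance is $n^{1/2}$ up to powers of $\log n$. For arbitrary rates it is $O(n^{3/4}\log^2 n)$.
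\end{abstract}

\textbf{A.M.S. Classification.} 60 K 35, 82 C 22, 82 C 24.

\section{Introduction}

Driven systems with a conservation law are often observed to be \emph{hyperuniform}: the amount of the conserved quantity in a large region has a variance of smaller order than the volume. This is hard to derive from the dynamics, because the stationary law is seldom explicit.

A classical example is the model of Derrida, Lebowitz, Speer and Spohn \cite{dlss1,dlss2}. It describes, at low noise, the boundary between the two phases of Toom's north-east-center automaton \cite{toom} when this boundary is pinned at the corner of a quadrant. The interface is coded by spins $\sigma_1,\sigma_2,\ldots\in\{+1,-1\}$. At rate $\lambda_\pm$, each spin of sign $\pm$ is exchanged with the first opposite spin to its right. There is a unique equilibrium measure, and the problem is to find the size of the fluctuations of the height $M_n=\sigma_1+\dots+\sigma_n$ under this measure.

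The prediction of \cite{dlss1,dlss2} is that the variance of $M_n$ grows with exponent $1/2$ when $\lambda_+=\lambda_-$ (the \emph{unbiased} case) and with exponent $2/3$ otherwise. In the unbiased case a logarithmic correction is expected, see Devillard and Spohn \cite{devillard} and Paczuski, Barma, Majumdar and Hwa \cite{paczuski}. Simulations can be found in \cite{subramanian,barkema}. The closest rigorous work is that of Crawford and Kozma \cite{crawford}. They proved that the first $n$ spins mix in linear time, and that far from the origin the equilibrium measure converges locally to a product measure. A small variance can therefore only come from weak correlations over long distances. To our knowledge, even the bound $\Var(M_n)=o(n)$ had not been proved.

\medskip

We show that in the unbiased case, for all large $n$,
$$ n^{1/2}(\log n)^{-28}\le \Var(M_n)\le Cn^{1/2}(\log n)^{7/2},$$
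which establishes the predicted exponent. For all rates we prove hyperuniformity in the form $\Var(M_n)\le Cn^{3/4}(\log n)^2$. We do not obtain the exponent $2/3$ of the biased case, nor the exact power of the logarithm in the unbiased one.

Our framework resembles the one used by Berestycki \cite{berestycki} for exchangeable fragmentation-coalescence processes. He builds compatible finite Markov chains from a single family of Poisson clocks, which yields a unique equilibrium. He then studies this measure, without any formula for it, through the balance equations of the finite chains. In the Toom interface the runs of equal spins split and merge, and the restrictions to $\{1,\dots,n\}$ are again Markov. Exchangeability is absent, and has to be recovered in a local and approximate form.

For the upper bound, the common clocks let us compare the process with a copy that is fed by a random walk at the origin and has a product equilibrium. We condition this walk to keep one sign. This event has probability of order $1/n$ and is independent of the original process, so tail estimates pass from one process to the other. For the lower bound, we write a balance equation across a cut and iterate it. It shows that the equilibrium is nearly exchangeable on windows of length almost $\sqrt n$.

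\medskip

Section 2 fixes the notation and Section 3 constructs the processes. The main results are stated in Section 4. Section 5 contains estimates on paths, and the longer proofs are gathered in Section 6.

Several tools are borrowed from the theory of hydrodynamic limits. Bounds on Dirichlet forms by entropy production go back to \cite{gpv}, and to \cite{els} for steady states. The dyadic replacement in Section 6.1 follows Gon\c calves and Jara \cite{gj}. The exponents in Proposition \ref{char} correspond to the resolvent bounds of \cite{lqsy,qv} for translation invariant lattice gases.

\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$ and $\eta_x=(1+\sigma_x)/2$. For a finite set $B$ let $S_B=\sum_{x\in B}\eta_x$, and let $S_n=S_{[n]}$, so that $M_n=2S_n-n$. Let $R^\pm_x$ be the largest $k\in\{0,\dots,x\}$ such that the $k$ spins ending at $x$ all have sign $\pm$, and put $R_x=R_x^++R_x^-$.

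Fix $\lambda_+,\lambda_->0$ and define
$$p=\frac{\sqrt{\lambda_-}}{\sqrt{\lambda_+}+\sqrt{\lambda_-}},\qquad q=1-p,\qquad J(u)=\lambda_+\frac u{1-u}-\lambda_-\frac{1-u}u .$$
Then $J(p)=0$. We set $\alpha=\lambda_+p/q=\lambda_-q/p$ and $v=J'(p)>0$. Let $\nu$ be the product measure with $\nu(\eta_x=1)=p$, and let $\xi_x=\eta_x-p$. We write $\mu[f]$ for the integral of $f$ under $\mu$, and $\KL$ for relative entropy. The constants $c,C$ may change from line to line. They depend only on $\lambda_\pm$ and, when there is one, on the exponent $A$ of the statement being proved.

Let $\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta)$, where $\eta^{x,x+1}$ is $\eta$ with the spins at $x$ and $x+1$ exchanged. For an interval $B$ put
$$D_B(f)=\sum_{\{x,x+1\}\subset B}\nu[(\nabla_xf)^2],$$
and let $\G_B$ be the $\sigma$-field generated by $S_B$ and the spins outside $B$.

We use the Poincar\'e and logarithmic Sobolev inequalities for symmetric exclusion \cite{yau,leeyau}. If $\mu$ is the uniform law on the configurations of an interval $B$ with a prescribed value of $S_B$, then
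\begin{equation}\label{lsi}
\Var_\mu(f)+\mu\Big[f^2\log\frac{f^2}{\mu[f^2]}\Big]\le C|B|^2\sum_{\{x,x+1\}\subset B}\mu[(\nabla_xf)^2],
\end{equation}
with a universal constant. Suppose that $\nu[G\,|\,\G_B]=0$ and $\nu[f^2]=1$, and let $\bar f=\nu[f\,|\,\G_B]$. Since $\nu[Gf^2]=\nu[G(f-\bar f)(f+\bar f)]$, the Cauchy--Schwarz inequality and (\ref{lsi}) give
\begin{equation}\label{block}
|\nu[Gf^2]|\le C\|G\|_\infty|B|\sqrt{D_B(f)}.
\end{equation}

We also use the inequalities of Hoeffding and Pinsker, the entropy inequality $\mu[F]\le\KL(\mu|\mu')+\log\mu'[e^F]$, and Bernstein's inequality. The latter says that a martingale started from $0$, with jumps bounded by $a$ and $\langle Z\rangle_T\le s^2$, satisfies $\P(|Z_T|\ge z)\le2\exp(-z^2/(2s^2+2az))$.

\section{Definition and construction of the processes}

\subsection{Poissonian construction}

Attach to each pair $(x,s)\in\N\times\{+,-\}$ an independent Poisson clock of rate $\lambda_s$. When $(x,s)$ rings, nothing happens unless $\sigma_x$ has sign $s$. In that case $\sigma_x$ is flipped, and so is the first spin of sign $-s$ to the right of $x$, if there is one. Applied on $[n]$, this rule defines a finite Markov chain. These chains are compatible under restriction, so they define a process on $\N$, the \emph{Toom process}.

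We shall also feed the system from the left. An \emph{input} is a real c\`adl\`ag step function $b$ whose jumps are $\pm1$ and do not occur at ring times. When $b$ jumps up, the first $-$ spin is flipped, and when $b$ jumps down, the first $+$ spin is flipped (if there is such a spin). A constant input gives back the Toom process.

\subsection{Heights and comparison}

For a process with input $b$, define
$$h(t,x)=b(t)-S_x(t),\qquad x\ge0 .$$

\begin{lemma}\label{compare}
Consider two processes with the same clocks and the same spins at time $t_0$. If their inputs satisfy $b\le b'$ on $[t_0,t_1]$, then $h(t,x)\le h'(t,x)$ for all $t\in[t_0,t_1]$ and all $x$.
\end{lemma}

\begin{proof}
A ring of $(x,+)$ raises $h(z)$ by one exactly when $z\ge x$ and all the spins of $[x,z]$ are $+$. A ring of $(x,-)$ lowers it by one exactly when $z\ge x$ and they are all $-$. For $z\ge x$ the new value of $h(z)$ is thus, respectively,
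$$\max\{h(z),\,h(x-1)-(z-x)\}\qquad\text{and}\qquad\min\{h(z),\,h(x-1)-1\}.$$
When the input takes the new value $b$, the new value of $h(z)$ is $\min\{b,\max\{h(z),b-z\}\}$. This last formula also holds if the input has not moved. All three maps are nondecreasing in $h$ and $b$, so the order at time $t_0$ is preserved.
\end{proof}

\subsection{Poisson input}

We call \emph{driven process} the process whose input is a random walk, independent of the clocks, that jumps at rate $\alpha$ in each direction. Its spins on $[n]$ form a Markov chain. The next lemma is a half-line version of the invariance of product measures on $\mathbb Z$ found in \cite{dlss2}.

\begin{lemma}\label{invariant}
The measure $\nu$ is invariant for the driven process.
\end{lemma}

\begin{proof}
We check the balance on $[n]$ for the rings $(x,+)$ and the upward jumps of the input. The other moves are treated symmetrically. The moves considered leave a configuration $\eta$ at rate $\lambda_+S_n+\alpha1_{\{S_n<n\}}$.

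For each $y$ with $\eta_y=1$, exactly one of them produces $\eta$ by turning $y$ into $+$. It is the ring at the last $-$ site of $\eta$ to the left of $y$, or the input if there is no such site. The previous configuration has weight $\nu(\eta)$ in the first case and $(q/p)\nu(\eta)$ in the second, so the flux is $\lambda_+\nu(\eta)$ in both. If $S_n<n$, one more move produces $\eta$, namely a ring at the last $-$ site of $\eta$ that finds no partner in $[n]$. Its flux is $\lambda_+(p/q)\nu(\eta)=\alpha\nu(\eta)$. Hence the incoming and outgoing fluxes agree.
\end{proof}

In the driven process, the drift of $h(\cdot,x)$ is the current
\begin{equation}\label{current}
j_x=\lambda_+R^+_x-\lambda_-R^-_x+\alpha1_{\{R^+_x=x\}}-\alpha1_{\{R^-_x=x\}}.
\end{equation}
Under $\nu$ neither $b$ nor $S_x$ has a mean drift, so $\nu[j_x]=0$.

\section{The equilibrium measure}

The following facts are known \cite{dlss2,crawford}. We recall the short argument.

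\begin{proposition}\label{unique}
The Toom process has a unique invariant probability measure $\rho$, which charges every configuration of $[n]$. For any initial state, the law of the first $n$ spins at any time $t\ge t_n:=2n/(\lambda_++\lambda_-)$ is within $e^{-cn}$ of $\rho$ in total variation.
\end{proposition}

\begin{proof}
After a ring of $(x,s)$ the spin at $x$ has sign $-s$, and the spins to its left are unchanged. Suitable rings at $1,2,\dots,n$, in this order, therefore lead to any configuration. The chains are irreducible, and their invariant laws are compatible and define $\rho$. If two copies with the same clocks agree on $[x-1]$, they agree on $[x]$ forever after the next ring at $x$. So they couple on $[n]$ within a sum of $n$ independent exponential times of rate $\lambda_++\lambda_-$.
\end{proof}

\subsection{Hyperuniformity}

Set
$$\eps_n=n^{1/4}(\log n)^{7/4}\ \text{ if }\lambda_+=\lambda_-,\qquad\eps_n=n^{3/8}\log n\ \text{ otherwise}.$$

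\begin{theorem}\label{upper}
For every $A>0$ there is a constant $C$ such that, for all $n\ge2$,
$$\rho\big(|M_n-(2p-1)n|>C\eps_n\big)\le Cn^{-A}.$$
In particular $\rho[(M_n-(2p-1)n)^2]\le C\eps_n^2=o(n)$.
\end{theorem}

\subsection{The unbiased exponent}

Suppose now that $\lambda_+=\lambda_-$. Then $\nu$ is uniform, and $\rho[M_n]=0$ by symmetry. For $y\le n$, let $g_y$ be the density with respect to $\nu$ of the law of $(\eta_y,\dots,\eta_n)$ under $\rho$. The quantity
$$D_y=D_{[y,n]}(\sqrt{g_y})$$
vanishes exactly when these spins are exchangeable.

\begin{proposition}\label{exch}
If $\lambda_+=\lambda_-$, then $D_{\lceil n/4\rceil}\le n^{-1/2}(\log n)^{15}$ for all large $n$.
\end{proposition}

\begin{theorem}\label{lower}
If $\lambda_+=\lambda_-$, then
$$\liminf_{n\to\infty}\rho\big(|M_n|>2n^{1/4}(\log n)^{-14}\big)\ge\tfrac12 .$$
\end{theorem}

Theorems \ref{upper} and \ref{lower} together give the predicted exponent.

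\begin{corollary}
If $\lambda_+=\lambda_-$, then for all large $n$
$$n^{1/2}(\log n)^{-28}\le\Var_\rho(M_n)\le Cn^{1/2}(\log n)^{7/2}.$$
\end{corollary}

The proofs are in Section 6.

\section{Path properties}

\subsection{Rare sets and additive functionals}

\begin{lemma}\label{rare}
A stationary finite Markov chain with law $\mu$ and total jump rate at most $Q$ visits a set $E$ during $[0,T]$ with probability at most $(1+QT)\mu(E)$.
\end{lemma}

\begin{proof}
The mean number of entrances into $E$ per unit time equals the mean number of exits, which is at most $Q\mu(E)$.
\end{proof}

\begin{lemma}\label{additive}
Start the driven process on $[N]$ from $\nu$. Let $B_i\subset[N]$ be distinct intervals of length $\ell$, and let $G_i$ satisfy $\nu[G_i\,|\,\G_{B_i}]=0$ and $|G_i|\le\gamma$. For deterministic continuous coefficients $a_i(t)$,
$$\log\E\exp\int_0^T\sum_ia_i(t)G_i(\eta(t))\,dt\le C\gamma^2\ell^3\int_0^T\sum_ia_i(t)^2dt .$$
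\end{lemma}

\begin{proof}
Let $\mathcal A$ be the generator and $W_t=\sum_ia_i(t)G_i$. By the Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{kl}, which does not require reversibility, the left side is at most
$$\int_0^T\sup_{\nu[f^2]=1}\big\{\nu[W_tf^2]+\nu[f\mathcal Af]\big\}\,dt .$$
Two adjacent opposite spins are exchanged at rate at least $\min(\lambda_+,\lambda_-)$, and each bond lies in at most $\ell$ of the $B_i$. Hence
$$-\nu[f\mathcal Af]\ge c\,D_{[N]}(f)\ge\frac c\ell\sum_iD_{B_i}(f).$$
On the other hand (\ref{block}) gives $|a_i\nu[G_if^2]|\le(c/\ell)D_{B_i}(f)+C\gamma^2\ell^3a_i^2$. Summing over $i$ completes the proof.
\end{proof}

\subsection{The height along a characteristic}

In the driven process, the height at site $n$ is close to the value that the input had about $n/v$ time units earlier.

\begin{proposition}\label{char}
Start the driven process from $\nu$. Let $w=\lceil\eps_n^2/\log n\rceil$ and $T=(n-2w)/v$. For every $A>0$ there is a constant $C$ such that, for all large $n$,
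$$\P\big(|h(T,n)+pn-b(0)|>C\eps_n\big)\le Cn^{-A}.$$
\end{proposition}

\section{Proofs}

Throughout this section $n$ is large and $L=\log n$.

\subsection{Proof of Proposition \ref{char}}

We work on $[2n]$. An event is called \emph{likely} if its probability is at least $1-Cn^{-A}$. Note that $\sqrt n\,L\le w=o(n)$.

\medskip\noindent\textbf{Step 1: smoothing.} Let $X$ be an auxiliary walk that starts uniformly on $\{n,\dots,n+w-1\}$, jumps one step to the left at rate $v$, and is stopped at $w$. Put $\psi_t(x)=\P(X_{T-t}=x)$ for $0\le t\le T$. The number of steps attempted up to time $T$ is Poisson with mean $n-2w$. Therefore
\begin{equation}\label{weights}
\psi_t(w)\le e^{-cL^2},\qquad\sum_{x>4w}\psi_0(x)\le e^{-cL^2},\qquad\max_x\psi_t(x)\le\frac1w .
\end{equation}
In particular $\sum_x\psi_t(x)^2\le1/w$. Define
$$Y(t)=\sum_x\psi_t(x)\,\big(h(t,x)+px\big).$$
The function $x\mapsto h(t,x)+px$ has increments $-\xi_x(t)$, and $\eta(0)$ and $\eta(T)$ both have law $\nu$. By (\ref{weights}), Hoeffding's inequality and a union bound, it is likely that
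$$|Y(0)-b(0)|+|Y(T)-h(T,n)-pn|\le C\sqrt{wL}\le C\eps_n .$$
It remains to bound $Y(T)-Y(0)$. Let $V_x=j_x-v\xi_x$. The forward equation of $X$ and (\ref{current}) give
\begin{equation}\label{decomp}
Y(T)-Y(0)=Z_T+\int_0^T\sum_{x>w}\psi_t(x)V_x(\eta(t))\,dt+\int_0^T\psi_t(w)j_w(\eta(t))\,dt,
\end{equation}
where $Z$ is a martingale. The last integral is at most $1$ in absolute value, by (\ref{weights}).

\medskip\noindent\textbf{Step 2: the martingale.} Let $r=\lceil CL\rceil$ with $C$ large, and let $\tau$ be the first time at which $[2n]$ contains $r$ consecutive equal spins. By Lemma \ref{rare}, it is likely that $\tau>T$. Up to time $\tau$, each move changes at most $r$ heights, each by one unit, and each height changes at rate at most $Cr$. So the jumps of the stopped martingale are at most $r/w$, and its bracket grows at rate at most $(r/w)\sum_x\psi_t(x)Cr=Cr^2/w$. By Bernstein's inequality, it is likely that
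$$|Z_T|\le C\sqrt{n/w}\,L^{3/2}\le C\eps_n .$$

\medskip\noindent\textbf{Step 3: conditional expectations of $V_x$.} Let $B=(x-\ell,x]$, and condition on $\G_B$, with $S_B=S$ and $0<S<\ell$. The $\ell-S$ minus spins cut the plus spins of $B$ into $\ell-S+1$ possibly empty groups, whose sizes are exchangeable. Hence $R^+_x$ has conditional mean $S/(\ell-S+1)$. The same argument applies to $R_x^-$, so
$$\nu[V_x\,|\,\G_B]=\lambda_+\frac S{\ell-S+1}-\lambda_-\frac{\ell-S}{S+1}-v\delta,\qquad\delta=\frac S\ell-p .$$
Suppose that $|\delta|\le\min(p,q)/2$. The right side is then
$$J(p+\delta)-v\delta+O(1/\ell)=O(\delta^2+1/\ell).$$
If $\lambda_+=\lambda_-=\lambda$, then $v=8\lambda$ and the right side equals
$$\frac{2\lambda\delta\,\ell(\ell+1)}{(\ell/2+1)^2-\ell^2\delta^2}-8\lambda\delta=O\big(|\delta|^3+|\delta|/\ell\big).$$
We put $\kappa=3$ in the unbiased case and $\kappa=2$ otherwise.

\medskip\noindent\textbf{Step 4: dyadic decomposition.} Let $\ell_k=2^k\ell_0$ and $\delta_k=\sqrt{(A+3)L/\ell_k}$, where $\ell_0=\lceil CL\rceil$ is such that $\delta_0\le\min(p,q)/2$. Let $K$ be the largest index with $\ell_K\le\sqrt n$.

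Fix $x>w$. For $0\le k\le K$, let $B_k=(x-\ell_k,x]$, let $\Pi_k$ be the conditional expectation given $\G_{B_k}$ under $\nu$, and let
$$E_k=\{|S_{B_k}/\ell_k-p|\le\delta_k\}.$$
Hoeffding's inequality gives $\nu(E_k^c)\le2n^{-2A-6}$. Let $\Pi_{-1}$ be the identity, $E_{-1}=E_0$, and $\Pi_{K+1}=\nu[\,\cdot\,]$. Define
$$G_{x,k}=(I-\Pi_k)\big(1_{E_{k-1}}\Pi_{k-1}V_x\big),\qquad0\le k\le K+1 .$$
On $E_0$ the block $B_0$ contains both signs, so $|G_{x,0}|\le\gamma_0:=CL$. By Step 3, $|G_{x,k}|\le\gamma_k:=C\delta_k^\kappa$ for $k\ge1$.

The $\sigma$-fields $\G_{B_k}$ decrease and $\nu[V_x]=0$. Without the indicators, the $G_{x,k}$ would therefore add up to $V_x$. Since $|V_x|\le Cn$, we get
$$\nu\Big[\Big|V_x-\sum_{k=0}^{K+1}G_{x,k}\Big|\Big]\le CLn^{-2A-5}.$$
By Markov's inequality, it is likely that the first integral in (\ref{decomp}) is within $1$ of $\sum_kI_k$, where
$$I_k=\int_0^T\sum_{x>w}\psi_t(x)G_{x,k}(\eta(t))\,dt .$$

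We claim that for every real $\theta$ and every $k\le K+1$,
\begin{equation}\label{subgauss}
\log\E\,e^{\theta I_k}\le C\theta^2\gamma_k^2\ell_k^3\,n/w .
\end{equation}
For $k\le K$ this is Lemma \ref{additive}. The variable $G_{x,K+1}$ is centered and depends only on the spins in $(x-\ell_K,x]$. Sort the sites $x$ by their residue modulo $\ell_K$, so that the variables in each class are independent under $\nu$. The inequalities of H\"older and Hoeffding give
$$\log\nu\Big[\exp\Big(\theta\sum_{x>w}\psi_t(x)G_{x,K+1}\Big)\Big]\le C\theta^2\gamma_{K+1}^2\ell_K/w .$$
Jensen's inequality in time then bounds $\log\E e^{\theta I_{K+1}}$ by $C\theta^2T^2\gamma_{K+1}^2\ell_K/w$. This proves (\ref{subgauss}), because $T\le Cn\le C\ell_K^2$.

There are $O(L)$ values of $k$. By (\ref{subgauss}) and a union bound, it is likely that
$$\sum_k|I_k|\le C\sqrt{nL/w}\,\Big(L^{5/2}+L^{\kappa/2}\sum_{k=1}^{K+1}\ell_k^{(3-\kappa)/2}\Big).$$
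For $\kappa=3$ the right side is at most $C\sqrt{n/w}\,L^3$. For $\kappa=2$ it is at most $C\sqrt{n/w}\,n^{1/4}L^{3/2}$. With our choice of $w$, it is at most $C\eps_n$ in both cases. \qed

\subsection{Proof of Theorem \ref{upper}}

Run the driven process on the time interval $[-t_n,T]$, started from $\nu$, and normalize the input by $b(0)=0$. Let $\eta^0$ be the Toom process with the same spins at time $-t_n$ and the same clocks, and let $S^0_n(t)$ be its number of plus spins in $[n]$. The process $\eta^0$ is independent of $b$.

Consider the event
$$E=\{b(t)\ge0\text{ for all }t\in[-t_n,T]\}.$$
Seen from time $0$, the past and the future of $b$ are independent symmetric simple random walks. Each of them stays nonnegative for a time of order $n$ with probability at least $c/\sqrt n$. Hence $\P(E)\ge c/n$.

On $E$, Lemma \ref{compare} applied to the inputs $0$ and $b$ gives $-S_n^0(T)\le h(T,n)$. Using the independence, and then Proposition \ref{char} with exponent $A+1$, we obtain
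$$\P\big(S^0_n(T)-pn<-C\eps_n\big)\,\P(E)\le\P\big(h(T,n)+pn>C\eps_n\big)\le Cn^{-A-1}.$$
So the first probability is at most $Cn^{-A}$. The event $\{b\le0\text{ on }[-t_n,T]\}$ gives the same bound for the upper tail. By Proposition \ref{unique}, the law of $S_n^0(T)$ is within $e^{-cn}$ of the law of $S_n$ under $\rho$. This proves the tail bound, and the moment bound follows by taking $A=2$. \qed

\subsection{Proof of Proposition \ref{exch}}

Rescaling time does not change $\rho$, so from now on $\lambda_+=\lambda_-=\alpha=1$. Let $H_y=\nu[g_y\log g_y]$. By convexity, $H_y$ and $D_y$ are nonincreasing in $y$. Put $r=4\lceil50L\rceil$.

We first record a consequence of Theorem \ref{upper}. Apply it with $A=28$ at each site $x\in(n^{1/4},n]$. Outside an event of $\rho$-probability at most $n^{-5}$, we have $|S_x-x/2|\le C\eps_n$ for all $x\le n$. Hence, for $\ell_*=\lceil C\eps_n\rceil$ with $C$ large, the event
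$$\mathcal T=\big\{\tfrac14\le S_B/|B|\le\tfrac34\text{ for all intervals }B\subset[n]\text{ with }|B|\ge\ell_*\big\}$$
satisfies $\rho(\mathcal T^c)\le n^{-5}$.

\begin{lemma}[Balance across a cut]\label{cut}
For $r<y\le n$,
$$D_y\le2r^2(H_{y-r}-H_y)+4^{1-r}+L\,\rho[(R_{y-1}-r)_+].$$
\end{lemma}

\begin{proof}
Write $g=g_y$, which is positive by Proposition \ref{unique}. The spins of $[y,n]$ change in two ways. There are the moves $\eta\to\eta'$ caused by the clocks in $[y,n]$, each of rate $1$. There are also the two input moves $\eta\to\eta^\pm$, which the clocks to the left of $y$ cause at rates $R^\pm_{y-1}$. Let
$$a_\pm=\rho[R^\pm_{y-1}\,|\,\eta_y,\dots,\eta_n].$$
The equilibrium equation for the function $\log g$ reads
$$0=\rho\Big[\sum_{\eta\to\eta'}\log\frac{g(\eta')}{g(\eta)}+\sum_\pm a_\pm\log\frac{g(\eta^\pm)}{g(\eta)}\Big].$$
Put $\Phi(a)=a\log a-a+1$. In the first sum we use $\log u\le u-1-(\sqrt u-1)^2$, and in the second we use $a\log u\le u-1+\Phi(a)$. The terms $u-1$ add up to $\nu[\mathcal Ag]$, where $\mathcal A$ is the generator of the driven process on $[y,n]$. This is zero by Lemma \ref{invariant}. Among the terms $(\sqrt u-1)^2$ we keep only the exchanges of adjacent spins, and obtain
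$$D_y\le\rho[\Phi(a_+)]+\rho[\Phi(a_-)].$$

Write $a_\pm=a'_\pm+a''_\pm$, where the two terms are the conditional means of $R^\pm_{y-1}\wedge r$ and of $(R^\pm_{y-1}-r)_+$. We have $\Phi(a)\le(a-1)^2$, and $\Phi'\le L$ on $(0,n]$. Thus
$$\Phi(a_\pm)\le(a'_\pm-1)^2+La''_\pm .$$
The variable $R^\pm_{y-1}\wedge r$ depends on the spins of $[y-r,y-1]$, and its mean under $\nu$ is $1-2^{-r}$. The relative entropy of these spins given $\eta_y,\dots,\eta_n$ has mean $H_{y-r}-H_y$. Pinsker's inequality now gives
$$\rho[(a'_\pm-1)^2]\le r^2(H_{y-r}-H_y)+2\cdot4^{-r},$$
and the lemma follows.
\end{proof}

The next lemma bounds the entropy and the long runs in terms of the Dirichlet form.

\begin{lemma}\label{close}
Let $y\le n/4$ and $1\le\ell\le\sqrt n$. Then
\begin{align}
H_y&\le C\ell^2D_y+Cn\eps_n^2/\ell^2,\label{ent}\\
\sum_{x=y+r}^n\rho[(R_x-r)_+]&\le CL\eps_n^3D_y+1.\label{runs}
\end{align}
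\end{lemma}

\begin{proof}
Cut $[y,n]$ into blocks with lengths in $[\ell,2\ell]$, and let $\Sigma$ be the vector of the block sums. Given $\Sigma$, the measure $\nu$ is a product of uniform laws. Since the logarithmic Sobolev inequality (\ref{lsi}) tensorizes, the laws of the spins of $[y,n]$ satisfy
\begin{equation}\label{cond}
\rho\big[\KL\big(\rho(\cdot\,|\,\Sigma)\,\big|\,\nu(\cdot\,|\,\Sigma)\big)\big]\le C\ell^2D_y .
\end{equation}
By the chain rule, $H_y$ is the left side of (\ref{cond}) plus the relative entropy of $\Sigma$. For a block $B$,
$$\nu(S_B=s)\ge(|B|+1)^{-1}\exp\big(-4(s-|B|/2)^2/|B|\big),$$
while $\rho[(S_B-|B|/2)^2]\le C\eps_n^2$ by Theorem \ref{upper}. The relative entropy of $\Sigma$ is therefore at most $C(n/\ell)(L+\eps_n^2/\ell)$. As $\ell L\le\eps_n^2$, this proves (\ref{ent}).

For (\ref{runs}), use the same construction with $\ell=\ell_*$. Cut each block further into segments with lengths in $[r/4,r/2]$. If $S_B/|B|\in[\frac14,\frac34]$, let $W_B$ be the number of segments of $B$ on which the spin is constant. Otherwise let $W_B=0$. Put $W=\sum_BW_B$.

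Suppose that $s/|B|\in[\frac14,\frac34]$. Under the product measure of density $s/|B|$ the segments are independent, and each is constant with probability at most $2(3/4)^{r/4}\le2n^{-14}$. Under the same measure, $\{S_B=s\}$ has probability at least $1/(|B|+1)$. Hence
$$\nu[e^{W_B}-1\,|\,S_B]\le(|B|+1)\big((1+4n^{-14})^{|B|}-1\big)\le n^{-11}.$$
It follows that $\log\nu[e^W|\,\Sigma]\le n^{-10}$. The entropy inequality, applied given $\Sigma$, and (\ref{cond}) yield
$$\rho[W]\le C\ell_*^2D_y+n^{-10}.$$

If $x\ge y+r$ and $R_x>r$, then $[x-r,x]$ contains a constant segment. A given segment is counted in this way by at most $r+1$ sites $x$. On $\mathcal T$ we also have $R_x<\ell_*$ for all $x$. So $\sum_{x\ge y+r}(R_x-r)_+$ is at most $\ell_*(r+1)W$ on $\mathcal T$, and it is always at most $n^2$. Taking expectations gives (\ref{runs}).
\end{proof}

We can now conclude. Let $m_0=\lfloor n/L^2\rfloor$, $\ell=\lceil\sqrt n/L^3\rceil$ and $y\le n/4$. Sum the inequality of Lemma \ref{cut} over the cuts $y+r+1,\dots,y+m_0$. The entropy differences add up to at most $rH_y$. By monotonicity of $D$ and Lemma \ref{close},
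$$(m_0-r)D_{y+m_0}\le CL^3\big(\ell^2D_y+n\eps_n^2/\ell^2\big)+CL^2\eps_n^3D_y+CL .$$
We have $L^3\ell^2/m_0\to0$ and $L^2\eps_n^3/m_0\to0$. For large $n$ it follows that
$$D_{y+m_0}\le\tfrac12D_y+Cn^{-1/2}L^{29/2}.$$
Start from the trivial bound $D_1\le2n$ and iterate $\lceil3L\rceil$ times. The final cut is still to the left of $n/4$, and the contribution of $D_1$ has become smaller than $1/n$. This proves the proposition. \qed

\subsection{Proof of Theorem \ref{lower}}

Set
$$\beta=n^{1/4}L^{-14},\qquad m=\lfloor nL^{-64}\rfloor,\qquad k=\lceil n^{1/2}L^{-27}\rceil,$$
and let $\pi_n=\rho(|S_n-n/2|\le\beta)$. We have to show that $\limsup\pi_n\le1/2$.

\medskip\noindent\textbf{Step 1: concentration at $n$ spreads to nearby sites.} Let $d$ be an integer in $[m/2,m]$, and run the stationary Toom process on $[n]$. Since $\eps_m=o(\beta)$, Theorem \ref{upper} with $A=3$ and Lemma \ref{rare} show that
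\begin{equation}\label{flat}
|S_d(t)-d/2|\le\beta\quad\text{for all }t\in[0,t_n]
\end{equation}
with probability $1-o(1)$, uniformly in $d$.

The spins of $(d,n]$, relabelled from $1$, form a process with input $-S_d(t)$. Its height at the last site is $-S_n(t)$. Let $\eta^0$ be the Toom process on these $n-d$ sites, with the same initial spins and the same clocks. On the event (\ref{flat}), Lemma \ref{compare} applies to the two constant inputs $-d/2\pm\beta$ and gives
$$\big|S_n(t_n)-d/2-S^0_{n-d}(t_n)\big|\le\beta .$$
By Proposition \ref{unique}, the law of $S^0_{n-d}(t_n)$ is within $o(1)$ of the law of $S_{n-d}$ under $\rho$. Therefore, uniformly in $x\in[n-m,n-m/2]$,
\begin{equation}\label{spread}
\rho(|S_x-x/2|\le2\beta)\ge\pi_n-o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: some nearby window fluctuates.} Let $y=\lceil n/4\rceil$. There are at least $m/3$ sites $x$ such that $x$ and $x+k$ both lie in $[n-m,n-m/2]$. Each bond belongs to at most $2k$ of the corresponding windows $B=(x-k,x+k]$, all of which are contained in $[y,n]$. By Proposition \ref{exch}, one of these windows satisfies
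\begin{equation}\label{good}
k^2D_B(\sqrt{g_y})\le6k^3D_y/m\le CL^{-2}.
\end{equation}
Fix such a window. Let $F$ be the indicator of $\{|S_{x+k}-S_x-k/2|\le4\beta\}$, and let $\chi$ be the indicator of $\{\frac14\le S_B/(2k)\le\frac34\}$. Since $2k\ge\ell_*$, we have $\rho(\chi=0)\le n^{-5}$.

Under $\nu$ and given $\G_B$, the variable $S_{x+k}-S_x$ is hypergeometric. When $\chi=1$, Stirling's formula bounds each of its point masses by $C/\sqrt k$. Thus
$$\chi\,\nu[F\,|\,\G_B]\le C\beta/\sqrt k\le CL^{-1/2}.$$
The function $G=\chi\,(F-\nu[F\,|\,\G_B])$ depends only on the spins in $B$. It is bounded by $1$ and has zero mean given $\G_B$. By (\ref{block}) and (\ref{good}),
$$|\rho[G]|=|\nu[Gg_y]|\le C/L .$$
Together these estimates show that $\rho[F]\to0$.

On the other hand, (\ref{spread}) at the two sites $x$ and $x+k$ gives $\rho[F]\ge2\pi_n-1-o(1)$. Hence $\limsup\pi_n\le1/2$. \qed

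\end{document}
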